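\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:\/}}{\hfill $\Box$\vskip 0.1in}

\newcommand{\GSN}{\textsc{Group-SN}}
\newcommand{\OBR}{\textsc{Oblivious Rounding}}
\newcommand{\FR}{\textsc{Forest Rounding}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\problem}[3]{\begin{center}\fbox{\begin{minipage}{0.96\textwidth}
\underline{#1}\\ {\em Input:} #2\\ {\em Output:} #3\end{minipage}}\end{center}}

\title{Group network design under node failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In group survivable network design we are given a graph with edge costs and $q$ pairs of node sets.
We seek a cheapest subgraph that joins each pair by a prescribed number, at most $k$, of disjoint paths.
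\begin{itemize}
\item
For node-disjoint paths we give, to our knowledge, the first non-trivial approximation algorithm
for general graphs and $k\ge 3$. Its expected ratio is $O(\sigma\log^5 n\,(k^2\log n+\log q))$,
where $\sigma=O(\log n\log\log n)$ is the stretch of random spanning trees.
\item
The same ratio holds for edge-disjoint paths, and for arbitrary lists of scenarios in which at most $k$
nodes and edges fail. For edge failures, this lowers the dependence on $k$ in these two problems
from $k^3\log k$ and $k^4$, respectively, to $k^2$.
\end{itemize}
For $2$-node-connectivity, it is known that buying each edge together with its path in a low-stretch tree
leads to a plain connectivity problem. We extend this reduction to any number of node failures,
by replacing the tree with a hierarchy of $O(k\log n)$ low-stretch forests.
\end{abstract}

\noindent{\em Keywords:} node-connectivity, group Steiner tree, low-stretch spanning tree, approximation algorithm

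\section{Introduction}\label{s:intro}

The {\sc Group Steiner Tree} problem \cite{GKR} and its multi-commodity version {\sc Set Connectivity} \cite{CEGS}
ask to connect sets of nodes, called {\bf groups}, rather than individual nodes.
This paper is about their fault-tolerant version, c.f. \cite{KKN,GKR10,CGL,CDELV,CLLZ,CJ}.
All graphs are undirected and all costs are non-negative.

\problem{{\sc Group Survivable Network} (\GSN)}
{A graph $G=(V,E)$ with edge costs $c$, and $q$ demands $(A,B,Z,r)$, where $A,B\subseteq V$ are disjoint groups,
$Z\subseteq V$ is a set of reliable nodes, and $r\ge 1$ is an integer.}
{A min-cost subgraph that has, for every demand, $r$ edge-disjoint paths from $A$ to $B$,
no two of which share a node outside $Z$.}

Let $k$ be the largest requirement $r$, and let $n=|V|+|E|$; in simple graphs $\log n=\Theta(\log|V|)$.
The choice $Z=V$ gives the edge-connectivity version.
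The choices $Z=\emptyset$ and $Z=A\cup B$ give the node-connectivity versions,
with disjoint and internally disjoint paths.
The problem is {\bf rooted} if $A=\{s\}$ for the same reliable node $s$ in all demands.

The edge-connectivity version was settled by Chen, Laekhanukit, Liao, and Zhang \cite{CLLZ},
with ratio $O(k^2\log k\log^6 n\,(k\log n+\log q))$. The node-connectivity version remained open.
Khandekar, Kortsarz, and Nutov \cite{KKN} obtained ratio $O(\sqrt{|V|}\log |V|)$ for the rooted case
with $k=2$ and disjoint groups. For $k\ge 3$ we know of no earlier guarantee in general graphs beyond the trivial ratio $q$.
We obtain a ratio that is polynomial in $k$, $\log n$ and $\log q$.
Under standard complexity assumptions, a ratio of this form is the best one can expect:
the case $k=1$ is $\Omega(\log^{2-\epsilon}n)$-hard \cite{HK},
and the case of singleton groups is $k^{\Omega(1)}$-hard \cite{CCK}.

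We go through two auxiliary problems.
An {\bf $(A,B)$-flow of value $\phi$} under edge capacities $x$ is a family of simple paths from $A$ to $B$,
with positive weights of total $\phi$, such that the paths through each edge $e$ have total weight at most $x_e$.
A triple $(S,A,B)$ of pairwise disjoint node sets is {\bf supported} by $x$ if $G-S$ has an $(A,B)$-flow of value $1$ under $x$.
We write $c(x)=\sum_e c(e)x_e$, and identify an edge set with the spanning subgraph that it forms.

\problem{\OBR}
{A graph $G=(V,E)$ with edge costs $c$ and capacities $x$, and integers $1\le k\le n$ and $M\ge 1$.}
{A random edge set $H$ such that for every supported triple $(S,A,B)$ with $|S|\le k$,
the probability that $H-S$ has no path from $A$ to $B$ is at most $1/M$.}

The triples are not part of the input. An algorithm for this problem has {\bf loss} $\beta=\beta(n,k,M)$
if it runs in polynomial time and $\E[c(H)]\le\beta\, c(x)$ whenever $|V|+|E|\le n$.

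\begin{theorem}\label{t:1}
An algorithm for {\OBR} with loss $\beta$ gives expected approximation ratio $2\beta(3n,k,2qn^k)$ for {\GSN}.
\end{theorem}

The second auxiliary problem is a plain connectivity problem on a forest.

\problem{\FR}
{A forest $D$ with at most $N$ nodes and edge capacities $y$.}
{A random edge set $F$ with the following property. If $X,Y$ are disjoint node sets, and a subforest $D'$ of $D$
has an $(X,Y)$-flow of value $1/16$ under $y$, then with probability at least $1/100$
some path of $D'$ from $X$ to $Y$ has all its edges in $F$.}

Here an algorithm has {\bf loss} $\alpha=\alpha(N)$ if it runs in polynomial time and $\Pr[g\in F]\le\alpha\, y_g$ for every edge $g$.

For a forest $T$ and an edge $e$, let $T[e]$ be the path in $T$ between the ends of $e$,
and let $T[e]=\emptyset$ if there is no such path. We use the following known result.
Given a graph with edge costs and at most $n$ nodes, one can sample in polynomial time a forest $T$,
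consisting of a spanning tree of each component, such that
\begin{equation}\label{e:stretch}
\E[c(T[e])]\le\sigma\, c(e)\quad\mbox{for every edge } e, \qquad\mbox{where } \sigma=O(\log n\log\log n).
\end{equation}
This is the theorem of Abraham and Neiman \cite{AN}, in the distributional form given by the duality of \cite{AKPW};
edges of cost zero are contracted first.
A recent preprint \cite{Haj} announces logarithmic stretch. We do not rely on it, but any better $\sigma$ improves our ratios accordingly.

Our main technical result is the following reduction.

\begin{theorem}\label{t:2}
An algorithm for {\FR} with loss $\alpha$ gives an algorithm for {\OBR} with loss
$O(\alpha(N)\,\sigma\log^2 n\,(k^2\log n+\log M))$, where $N=O(n\log n)$.
\end{theorem}

The next statement is a variant of the known rounding procedures on trees \cite{GKR,CEGS,CGL}.
We include a proof, since our forests may have large height.

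\begin{theorem}\label{t:3}
{\FR} admits loss $O(\log^3 N)$.
\end{theorem}

Combining the three theorems, we get:

\begin{corollary}\label{c:main}
{\GSN} admits expected approximation ratio $O(\sigma\log^5 n\,(k^2\log n+\log q))$,
also with respect to its natural flow relaxation.
The algorithm always returns a feasible solution, and its expected running time is polynomial even when $k$ is part of the input.
\end{corollary}

Table~\ref{tbl} compares our ratios with the earlier ones. The rows on node failures are the main contribution.
For edge failures we gain in the dependence on $k$; for constant $k$,
the earlier bounds are better than ours by the factor $\sigma/\log n$.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|c|c|}\hline
{\bf problem} & {\bf failures} & {\bf previous} & {\bf this paper}\\\hline
\GSN, rooted, $k=2$, disjoint groups & nodes & $O(\sqrt{|V|}\log|V|)$ \cite{KKN} & $O(\sigma\log^6 n)$\\\hline
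\GSN & nodes & -- & $O(k^2\sigma\log^6 n)$\\\hline
\GSN & edges & $O(k^3\log k\log^7 n)$ \cite{CLLZ} & $O(k^2\sigma\log^6 n)$\\\hline\hline
{\sc Bulk Group-SN} & nodes & -- & $O(k^2\sigma\log^6 n)$\\\hline
{\sc Bulk Group-SN} & edges & $O(k^4\log^7 n)$ \cite{CJ} & $O(k^2\sigma\log^6 n)$\\\hline
\end{tabular}
\caption{Ratios in general graphs for $q=n^{O(k)}$. {\sc Bulk Group-SN} is defined in Section~\ref{s:appl}.}
\label{tbl}
\end{table}

Our starting point is the method of Nutov \cite{N} for $2$-node-connectivity problems.
He samples a low-stretch tree $T$, buys each edge $e$ together with $T[e]$,
and thereby reduces $2$-connectivity to a {\sc Group Steiner Tree} instance on the edges.
This builds on the edge-connectivity algorithms of Gupta, Krishnaswamy, and Ravi \cite{GKR09,GKR10} and of Belgi and Nutov \cite{BN}.
The difficulty with several node failures is that a failed node of high degree breaks $T$ into many pieces.
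We construct $O(k\log n)$ forests such that each failure set $S$ determines only $O(k^2\log n)$ special nodes, called ports.
Every path that avoids $S$ can then be cut into segments. Each segment can be rerouted inside one forest,
and each cut edge is joined to a port by one of its own tree paths.
It remains to connect the two sides of every bipartition of the ports, and this is a plain connectivity problem on a forest.

Two further ingredients come from earlier work.
The idea of repeatedly setting aside high-degree nodes, so that a small failure set misses one of the sets removed,
is due to Duan and Pettie \cite{DP10}, who used it for connectivity oracles; see also \cite{DP20}, and \cite{DGR} for a version with tree covers.
Union bounds over the bipartitions of a few surviving pieces were used for edge failures in \cite{GKR09,CLLZ}.

We mention some other related results. For singleton groups, node-connectivity requirements admit ratio $O(k^3\log n)$ \cite{CK}.
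For general groups and edge failures, a bicriteria algorithm \cite{CGL} preceded the algorithm of \cite{CLLZ},
which Chekuri and Jain \cite{CJ} extended to non-uniform failure models.
These three papers use R\"acke's trees \cite{R}, and the last two rely on capping the capacity of each edge that may fail.
This does not limit the damage done by a failed node of large degree.
Low-stretch trees were recently used in \cite{LMT} for online node-connectivity requirements up to $2$.
A more restrictive problem, in which all paths must end at the same node of the group,
is studied in \cite{CDELV} on graphs of small treewidth. Our results do not cover that problem, and they do not cover node costs.

Section~\ref{s:1} proves Theorem~\ref{t:1}, Section~\ref{s:2} proves Theorem~\ref{t:2}, and Section~\ref{s:3} proves Theorem~\ref{t:3}.
Section~\ref{s:appl} gives two more applications.

\section{Reducing {\GSN} to {\OBR} (Theorem~\ref{t:1})}\label{s:1}

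We may assume that the instance is feasible, so $k\le|E|$.
Subdivide every edge $e$ by a new node, which is not reliable in any demand, and give each half cost $c(e)/2$.
The resulting graph $G'$ has $n$ nodes, and at most $3n$ nodes and edges together.
Every path of $G'$ between the two groups of a demand contains a new node.
Paths between original nodes that share no new node are edge-disjoint.
So by Menger's theorem, a subgraph $H'$ of $G'$ satisfies the demand $(A,B,Z,r)$ if and only if
\begin{equation}\label{e:menger}
H'-S \mbox{ has a path from $A\setminus S$ to $B\setminus S$, for all $S\subseteq V(G')\setminus Z$ with $|S|<r$.}
\end{equation}

The {\bf flow relaxation} asks for capacities $x\ge 0$ on $G'$ that minimize $c(x)$ under the following constraint.
For every demand there is an $(A,B)$-flow of value $r$ under $x$,
in which the paths that contain any given node outside $Z$ have total weight at most $1$.
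After the usual splitting of nodes, this is a linear program of polynomial size.
Its optimum is at most the optimum of the instance. Let $x$ be an optimal solution.

Consider a demand and a set $S$ as in (\ref{e:menger}). The flow paths that meet $S$ have total weight at most $|S|\le r-1$.
Hence the triple $(S,A\setminus S,B\setminus S)$ is supported by $x$.
There are at most $qn^k$ such triples.
Thus {\OBR} with $M=2qn^k$ returns a feasible subgraph $H'$ with probability at least $1/2$.
We test feasibility by maximum flow computations, and repeat independently until the test succeeds.
Conditioning on feasibility at most doubles the expected cost.
Finally, we return the edges of $G$ that have both halves in $H'$.
This keeps all paths between original nodes and does not increase the cost. Theorem~\ref{t:1} follows.

\section{Reducing {\OBR} to {\FR} (Theorem~\ref{t:2})}\label{s:2}

We first construct the forests and establish their structure. Then we describe the rounding.

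Let $T$ be a forest, $U$ a node set, and $v$ a node of $T$.
The {\bf $U$-degree} $d^U_T(v)$ is the number of neighbors $p$ of $v$ in $T$ such that the component of $T-v$ containing $p$ meets $U$.
The {\bf excess} of $v$ is $\ex^U_T(v)=\max\{d^U_T(v)-2,0\}$.

\begin{lemma}\label{l:ex}
$\sum_v \ex^U_T(v)\le|U|$.
\end{lemma}
\begin{proof}
Let $T'$ be the union of the paths of $T$ that have both ends in $U$.
If $d^U_T(v)\ge 2$, then $v$ is in $T'$ and has degree $d^U_T(v)$ there.
In any forest, the sum of $\deg(v)-2$ over the nodes of degree at least $3$ is at most the number of leaves.
All leaves of $T'$ are in $U$.
\end{proof}

Put $t=2k$, $L=\lfloor\log_2 n\rfloor+1$, and $U_1=V$. For each {\bf level} $i=1,\ldots,L$ do the following.
\begin{enumerate}
\item Set $W\gets\emptyset$, and set the load of every node to $0$.
\item For $j=1,\ldots,t$:
\begin{enumerate}
\item Sample a spanning forest $T_{ij}$ of $G-W$ that satisfies (\ref{e:stretch}).
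\item Add $\ex^{U_i}_{T_{ij}}(v)$ to the load of each node $v$ of $T_{ij}$.
\item Add to $W$ all nodes whose load exceeds $2t$.
\end{enumerate}
\item Set $U_{i+1}\gets W$.
\end{enumerate}
We call the collection of the forests $T_{ij}$ the {\bf backbone}.
Since $W$ only grows within a level, $T_{ij}$ is a spanning forest of an induced subgraph of $G$ that contains $G-U_{i+1}$.
The sets $U_i$ need not be nested.

Now fix an outcome of the backbone and a set $S\subseteq V$ with $|S|\le k$.
The forest $T_{ij}$ is {\bf bad} if some node of $S$ enters $W$ in iteration $j$ of level $i$, and it is {\bf good} otherwise.
A component of $T_{ij}-S$ is {\bf large} if it meets $U_i$.
A node $p\notin S$ is a {\bf port} if, for some good forest $T_{ij}$,
it lies in a large component of $T_{ij}-S$ and is adjacent in $T_{ij}$ to a node of $S$.

\begin{lemma}\label{l:ports}
$U_{L+1}=\emptyset$, at least half of the forests of each level are good, and there are at most $8k^2L$ ports.
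\end{lemma}
\begin{proof}
By Lemma~\ref{l:ex}, the total load at the end of level $i$ is at most $t|U_i|$.
Every node of $U_{i+1}$ has load above $2t$, so $|U_{i+1}|\le|U_i|/2$. Hence $|U_{L+1}|\le n/2^L<1$.

A node enters $W$ at most once in each level, so each level has at most $k=t/2$ bad forests.

Fix $v\in S$ and a level $i$. If $v$ enters $W$ in iteration $j$, then $T_{ij}$ is bad,
the later forests of this level do not contain $v$, and the excesses of $v$ in the earlier forests sum to at most $2t$.
If $v$ never enters $W$, then its excesses in all forests of this level sum to at most $2t$.
In both cases, the $U_i$-degrees of $v$ in the good forests of level $i$ sum to at most $2t+2t=8k$.
If a neighbor $p$ of $v$ in $T_{ij}$ lies in a large component of $T_{ij}-S$, then $p$ is counted in $d^{U_i}_{T_{ij}}(v)$.
Summing over $v\in S$ and over the levels gives at most $8k^2L$ ports.
\end{proof}

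A {\bf column} is a sequence $T_1,\ldots,T_L$, where $T_i$ is a forest of level $i$. It is good if all its forests are good.
Given a good column, an edge $e$ of $G-S$ is {\bf anchored} if, for some $i$,
the path $T_i[e]$ has a subpath that avoids $S$ and joins an end of $e$ to a port.
The following lemma is the heart of the reduction.

\begin{lemma}\label{l:cut}
Let $T_1,\ldots,T_L$ be a good column and let $P$ be a simple path in $G-S$.
Then some anchored edges can be deleted from $P$ so that each remaining subpath, called a {\bf segment},
has all its nodes in a single component of $T_i-S$, for some level $i$ that depends on the segment.
(A segment may be a single node.)
\end{lemma}
\begin{proof}
We prove, by induction on $i=1,\ldots,L$, that the statement holds for paths that avoid $U_{i+1}$.
Since $U_{L+1}=\emptyset$, the case $i=L$ is the lemma.

Let $P$ avoid $U_{i+1}$. Then all nodes of $P$ lie in one tree of $T_i$.
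Delete from $P$ every edge whose ends lie in different components of $T_i-S$, at least one of which is large.
Let $e=ab$ be a deleted edge, with $a$ in a large component. The path $T_i[e]$ contains a node of $S$.
Walk along it from $a$, and let $p$ be the node just before the first node of $S$.
Then $p$ lies in the same component of $T_i-S$ as $a$, so $p$ is a port. Thus $e$ is anchored.

Consider a subpath $P'$ that remains. If some node of $P'$ is in a large component of $T_i-S$,
then all nodes of $P'$ are in this component, and we make $P'$ a segment.
Otherwise $P'$ avoids $U_i$. This is impossible for $i=1$, as $U_1=V$.
For $i>1$ we apply the induction hypothesis to $P'$.
\end{proof}

We can now describe the algorithm. It constructs the backbone once.
It then performs
\[
R=\lceil 1600\,(8k^2L+\ln M)\rceil
\]
independent {\bf rounds}, and returns the set $H$ of all edges bought. A round is as follows.
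\begin{enumerate}
\item
Choose a column $T_1,\ldots,T_L$, picking the forest of each level uniformly and independently.
\item
Let $D$ be the disjoint union of copies of $T_1,\ldots,T_L$, extended as follows.
For every $i$, every node $u$ of $T_i$, and every edge $e$ of $G$ incident to $u$,
attach a new leaf $(i,u,e)$ to the copy of $u$ in $T_i$ by a {\bf pendant edge}.
\item
Give this pendant edge capacity $x_e$. Give each edge $g$ of $T_i$ capacity $y_g=\sum_{e:\,g\in T_i[e]}x_e$.
\item
Let $F$ be the output of {\FR} on $D$. Buy every non-pendant edge of $F$.
For every pendant edge of $F$, with leaf $(i,u,e)$, buy $e$ together with all the paths $T_1[e],\ldots,T_L[e]$.
\end{enumerate}
The forest $D$ has at most $N=2nL$ nodes. The algorithm runs in polynomial time, and it makes no use of $S$ or of the ports.

\begin{lemma}\label{l:cost}
The expected cost of a round is $O(\alpha(N)\,\sigma L^2)\, c(x)$, where the expectation includes the choice of the backbone.
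\end{lemma}
\begin{proof}
Given the backbone and the column, the expected cost is at most $\alpha(N)$ times
\[
\sum_{i}\sum_{e}x_e\,c(T_i[e])\;+\;2L\sum_e x_e\Big(c(e)+\sum_i c(T_i[e])\Big).
\]
The first term accounts for the non-pendant edges. The second accounts for the pendant edges, of which there are at most $2L$ for each $e$.
Conditioned on the forests sampled before it, each $T_{ij}$ satisfies $\E[c(T_{ij}[e])]\le\sigma c(e)$.
This also holds when an end of $e$ has been removed, since then $T_{ij}[e]=\emptyset$.
The indices of the column are independent of the backbone, so $\E[c(T_i[e])]\le\sigma c(e)$, and the bound follows.
\end{proof}

\begin{lemma}\label{l:round}
Fix the backbone, a supported triple $(S,A,B)$ with $|S|\le k$, and a coloring of the ports by red and blue.
With probability at least $1/1600$, the edges bought in a round contain a path (possibly a single node) that avoids $S$,
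starts in $A$ or at a red port, and ends in $B$ or at a blue port.
\end{lemma}
\begin{proof}
The column $T_1,\ldots,T_L$ of the round may contain bad forests, so we couple it with a good column.
If $T_i$ is good, let $T'_i=T_i$ and call level $i$ {\bf active}.
Otherwise let $T'_i$ be a good forest of level $i$, chosen uniformly and independently.
Forests are identified here with their indices $j$.
If level $i$ has $t_i$ good forests, then $T'_i$ equals any given one of them with probability $1/t_i$,
and it equals that forest with level $i$ active with probability $1/t$.
Hence, conditioned on $T'_1,\ldots,T'_L$, the levels are active independently, each with probability $t_i/t\ge 1/2$.

Fix an $(A,B)$-flow of value $1$ in $G-S$, with weights $f_P$.
The choices in this paragraph depend only on the column $T'_1,\ldots,T'_L$.
For every edge $e$ that is anchored with respect to this column, fix a level $\ell(e)$ and a port $p(e)$ that witness this.
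Give $e$ the color of $p(e)$.
Cut every flow path $P$ into segments by Lemma~\ref{l:cut}.
Regard the start of $P$ as red and its end as blue.
In the sequence formed by the start, the deleted edges in their order on $P$, and the end,
some red item is immediately followed by a blue item.
Choose such a pair. Let $P^*$ be the segment between the two items, and let $i(P)$ be its level in Lemma~\ref{l:cut}.

Call $P$ {\bf usable} if level $i(P)$ is active, and level $\ell(e)$ is active for each of the at most two deleted edges $e$ next to $P^*$.
This involves at most three levels, so $P$ is usable with probability at least $1/8$.
The total weight of the usable paths is at most $1$ and has expectation at least $1/8$.
It is therefore at least $1/16$ with probability at least $1/16$.
Condition on a pair of columns for which this happens.

Let $D'$ be obtained from $D$ by deleting all copies of the nodes of $S$.
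Let $X$ consist of the copies of the nodes of $A$, and of the leaves $(i,u,e)$ such that $e$ is a red anchored edge and level $\ell(e)$ is active.
Define $Y$ in the same way from $B$ and the blue anchored edges. The sets $X$ and $Y$ are disjoint.
We claim that $D'$ has an $(X,Y)$-flow of value at least $1/16$.

Let $P$ be usable, let $i=i(P)$, and let $u$ and $w$ be the first and the last node of $P^*$.
Take the path from $u$ to $w$ in the copy of $T_i=T'_i$. By Lemma~\ref{l:cut} it avoids $S$.
If $P^*$ is preceded by a deleted edge $e$, extend this path to the leaf $(i,u,e)$.
If $P^*$ is followed by a deleted edge $e'$, extend it to the leaf $(i,w,e')$.
The result is a simple path of $D'$ from $X$ to $Y$, and we give it weight $f_P$.
It uses the pendant edge of a leaf $(i,u,e)$ only if $e\in P$, so this pendant edge carries weight at most $x_e$.
It uses an edge $g$ of $T_i$ only if $g\in T_i[e]$ for some $e\in P^*$,
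because the union of the paths $T_i[e]$, $e\in P^*$, connects $u$ to $w$.
Thus $g$ carries weight at most
\[
\sum_{e:\,g\in T_i[e]}\ \sum_{P\ni e}f_P\ \le\ \sum_{e:\,g\in T_i[e]}x_e\ =\ y_g .
\]
This proves the claim.

So with probability at least $1/100$, the set $F$ contains all edges of a path of $D'$ from $X$ to $Y$.
This path has at least one edge. Its non-pendant edges are bought, and they avoid $S$.
Its end in $X$ is either a copy of a node of $A$, or a leaf $(i,u,e)$ whose pendant edge is in $F$.
In the latter case we have bought $e$ and $T_{\ell(e)}[e]=T'_{\ell(e)}[e]$,
and these connect $u$ to the red port $p(e)$ while avoiding $S$.
The end in $Y$ is symmetric. Hence the required path is bought with probability at least $\frac{1}{16}\cdot\frac{1}{100}$.
\end{proof}

Fix the backbone and a supported triple $(S,A,B)$ with $|S|\le k$.
Given the backbone, the rounds are independent. By Lemmas~\ref{l:ports} and~\ref{l:round},
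the probability that there is a coloring of the ports for which no round buys a path as in Lemma~\ref{l:round} is at most
\[
2^{8k^2L}\,e^{-R/1600}\le 1/M .
\]
Suppose that $H-S$ has no path from $A$ to $B$. Color a port red if it is reachable from $A$ in $H-S$, and blue otherwise.
For this coloring $H$ contains no path as in Lemma~\ref{l:round}.
So $H-S$ has no path from $A$ to $B$ with probability at most $1/M$.

By Lemma~\ref{l:cost}, $\E[c(H)]=O(R\,\alpha(N)\,\sigma L^2)\,c(x)$,
where $R=O(k^2\log n+\log M)$ and $L=O(\log n)$. The proof of Theorem~\ref{t:2} is complete.

\section{Rounding on a forest (Theorem~\ref{t:3})}\label{s:3}

Let $Q=\lceil\log_2N\rceil+5$, so that $N2^{-Q}\le 1/32$.
We start with the rooted case, which is the rounding of Garg, Konjevod, and Ravi \cite{GKR}.

\begin{lemma}\label{l:root}
Given a rooted tree with at most $N$ nodes and edge capacities $z$,
one can sample in polynomial time a subtree containing the root such that:
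\begin{itemize}
\item[(i)] Each edge $g$ is in the subtree with probability at most $2z_g$.
\item[(ii)] For every flow from the root under $z$ with value in $[1/2,1]$,
the subtree contains one of the flow paths with probability at least $1/(4Q)$.
A flow path may consist of the root alone.
\end{itemize}
\end{lemma}
\begin{proof}
For a node $v$, let $h(v)$ be the largest $j\in\{1,\ldots,Q\}$ such that the path from the root to $v$
has an edge of capacity at most $2^{-j}$, and let $h(v)=0$ if there is no such $j$.
The function $h$ does not decrease as we move away from the root.
Mark each edge independently, where the edge from a parent $u$ to a child $v$ is marked with probability $2^{h(u)-h(v)}$.
A node $v$ is {\bf reached} if $h(v)<Q$ and all edges between the root and $v$ are marked.
The reached nodes form the subtree.

If $h(v)<Q$, then $v$ is reached with probability $2^{-h(v)}$, and its parent edge has capacity above $2^{-h(v)-1}$. This gives (i).

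For (ii), discard the flow paths that use an edge of capacity at most $2^{-Q}$. They have total weight at most $1/32$.
Let $f_a$ be the weight of the remaining flow that ends at the node $a$. Then $\psi=\sum_a f_a$ lies in $[1/4,1]$,
and $h(a)<Q$ whenever $f_a>0$.
Let $\xi$ be the sum of $f_a2^{h(a)}$ over the reached nodes $a$. Then $\E[\xi]=\psi$.
Writing $a\wedge b$ for the lowest common ancestor of $a$ and $b$, we have
\[
\E[\xi^2]=\sum_{a,b}f_af_b\,2^{h(a\wedge b)} .
\]
Fix $a$ with $f_a>0$, and fix $j\in\{1,\ldots,Q-1\}$. Every $b$ with $h(a\wedge b)=j$ lies below the first edge
of capacity at most $2^{-j}$ on the path from the root to $a$. So these nodes $b$ have total weight at most $2^{-j}$.
The same bound holds for $j=0$, as $\psi\le 1$. Therefore $\E[\xi^2]\le\psi Q$, and
$\Pr[\xi>0]\ge\E[\xi]^2/\E[\xi^2]\ge\psi/Q\ge 1/(4Q)$.
\end{proof}

For the general case, take a centroid decomposition of $D$.
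Namely, in each tree of $D$ choose a node $v$ whose removal leaves components of at most half the size,
denote this tree by $D_v$, delete $v$, and recurse on the components.
Each node lies in at most $\log_2N+1$ of the trees $D_v$.
Each path of $D$ contains a node $v$ such that the whole path lies in $D_v$; this is the first of its nodes to be deleted.

Independently for every node $v$ and every $s\in\{0,\ldots,Q\}$, {\bf select} the pair $(v,s)$ with probability $2^{-s}$.
For each selected pair, apply Lemma~\ref{l:root} independently $8Q$ times to $D_v$, with root $v$ and capacities $z=2^sy$.
Let $F$ be the set of edges of all the sampled subtrees.
A single pair $(v,s)$ puts an edge $g$ of $D_v$ into $F$ with probability at most $2^{-s}\cdot 8Q\cdot 2\cdot 2^sy_g$. Thus
\[
\Pr[g\in F]\le 16Q(Q+1)(\log_2N+1)\,y_g=O(\log^3N)\,y_g .
\]

Now consider an $(X,Y)$-flow of value $1/16$ in a subforest $D'$.
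Assign each flow path to a node $v$ on it such that the path lies in $D_v$, and let $\phi_v$ be the weight assigned to $v$.
The nodes with $\phi_v>2^{-Q}$ receive total weight at least $1/16-1/32=1/32$.
For such a node $v$, choose $s\in\{0,\ldots,Q\}$ with $1/2<2^s\phi_v\le 1$.
Split the paths assigned to $v$ at $v$, and multiply their weights by $2^s$.
We get a flow from $v$ to $X$ and a flow from $v$ to $Y$.
Each of them lies in $D'$ and in $D_v$, respects the capacities $2^sy$, and has value in $[1/2,1]$.

If $(v,s)$ is selected, then by Lemma~\ref{l:root} each of the two flows has a path in one of the $8Q$ sampled subtrees,
except with probability at most $(1-\frac{1}{4Q})^{8Q}\le e^{-2}$.
So both do with probability at least $1-2e^{-2}>1/2$.
In that case $F$ contains a path of $D'$ from $X$ to $Y$.
Hence $v$ yields such a path with probability at least $2^{-s}/2\ge\phi_v/2$.
These events are independent for distinct nodes $v$, so one of them occurs with probability at least $1-e^{-1/64}>1/100$.
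This establishes Theorem~\ref{t:3}.

\section{Additional applications}\label{s:appl}

Since the rounding does not look at the failure sets, it applies to non-uniform failure models as well.
The following problem was studied by Chekuri and Jain \cite{CJ} when only edges fail.

\problem{{\sc Bulk Group-SN}}
{A graph $G=(V,E)$ with edge costs, and $q$ scenarios $(S,A,B)$, where $S\subseteq V\cup E$, $|S|\le k$, and $A,B\subseteq V\setminus S$.}
{A min-cost subgraph $H$ such that $H-S$ has a path from $A$ to $B$ in every scenario.}

This problem also admits expected ratio $O(\sigma\log^5 n\,(k^2\log n+\log q))$.
Discard the scenarios in which $A$ meets $B$, as they always hold.
Subdivide the edges as in Section~\ref{s:1}, and replace each failed edge by its new node.
Compute capacities $x$ of minimum cost under which every scenario is a supported triple.
This is a linear program of polynomial size, and it is a relaxation of the problem.
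Apply Theorems~\ref{t:2} and~\ref{t:3} with $M=2q$, and repeat until the result is feasible.

For edge failures, the ratio in \cite{CJ} is $O(k^3\log^6 n\,(k\log n+\log q'))$, where $q'$ is the number of pairs of groups.
There are at most $(n+1)^k$ failure sets, so $\log q=O(k\log n+\log q')$.
Our ratio is therefore $O(\sigma\log^5 n\,(k^2\log n+\log q'))$.

The second application is a domination problem. It asks that the part of the network
that stays connected to a root should remain dominating after failures.

\problem{{\sc Fault-Tolerant Dominating Subgraph}}
{A graph $G=(V,E)$ with edge costs, a root $s\in V$, and an integer $k$.}
{A min-cost subgraph $H$ such that for every node $v$ and every $S\subseteq V\setminus\{s,v\}$ with $|S|<k$,
the component of $s$ in $H-S$ contains $v$ or a neighbor of $v$ in $G$.}

Let $\Gamma[v]$ consist of $v$ and its neighbors in $G$. The condition for $v$ always holds if $s\in\Gamma[v]$.
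For each other node $v$, create the demand $(\{s\},\Gamma[v],\{s,v\},k)$.
Every edge has an end outside $\{s,v\}$, so an edge in a separating set can be replaced by an unreliable node.
By Menger's theorem, the demand is therefore equivalent to the condition for $v$.
As $q\le n$, Corollary~\ref{c:main} gives expected ratio $O(k^2\sigma\log^6 n)$.

\end{document}
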